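# Christol's conjecture for ${}_3F_2$ series and for periods of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Christol conjectured that every $G$-function with integer coefficients is the diagonal of a rational function. We prove this for all hypergeometric series of height at most two, and for all ${}_3F_2$ series with rational parameters. This settles his test case ${}_3F_2(\frac19,\frac49,\frac59;\frac13,1;t)$. We also prove it for all periods of families of curves, and hence for all second-order equations of geometric origin. That proof rests on a new linear independence theorem for the Cartier operator. For irreducible hypergeometric series of any height, we deduce the conjecture from the generalized Hodge conjecture.

## 1. Introduction

Can $G$-functions be described by explicit formulas? Fischler and Rivoal asked whether they are all polynomials in algebraic pullbacks of hypergeometric series. Dreyfus and Rivoal [DR] answered no for rational pullbacks of bounded degree. Fresán, Lam and Qin [FLQ] answered no in general, with counterexamples of order two.

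Two conjectural positive answers remain. The Bombieri–Dwork conjecture says that every $G$-function satisfies an equation *of geometric origin*, that is, a product of factors of Picard–Fuchs operators. Christol's conjecture predicts a formula when the coefficients are integers.

The *diagonal* of $\sum c_{\mathbf n}x^{\mathbf n}$ is $\sum c_{n,\dots,n}t^n$. Rational functions whose diagonals we take are regular at the origin. A series is *almost integral* if its coefficients lie in $\mathcal O_K[1/M]$ for some number field $K$ and integer $M$. Christol [C2, C3] conjectured that every almost integral (equivalently, globally bounded) $G$-function is the diagonal of a rational function. The conjecture is open [Li].

### Previous results

The main testing ground has been the hypergeometric series
$$f(t)=\sum_{n\ge0}\frac{(\alpha_1)_n\cdots(\alpha_q)_n}{(\beta_1)_n\cdots(\beta_q)_n}t^n,\qquad \alpha_i,\beta_j\in\mathbb Q\setminus\mathbb Z_{\le0},\quad\beta_q=1.\tag{1}$$
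Its *height* is $m=\#\{j:\beta_j\in\mathbb Z\}-\#\{i:\alpha_i\in\mathbb Z\}$. It is *irreducible* if no $\alpha_i-\beta_j$ is an integer.

The conjecture was known for ${}_2F_1$, for height one [C2, BH], and for Hadamard products of algebraic series. As a first case beyond these, Christol proposed in the 1980s the globally bounded series
$${}_3F_2\left(\tfrac19,\tfrac49,\tfrac59;\tfrac13,1;t\right).\tag{2}$$
A list of 116 potential counterexamples of type ${}_3F_2$ appears in [BBCHM]. About a third were shown to be diagonals by explicit identities [AKM, BY]. The series (2) was still undecided in 2026 [CF].

At an ordinary point, or a point of finite local monodromy, the André–Christol conjecture predicts that almost integral solutions are algebraic. For Picard–Fuchs equations, Lam and Litt [LL] proved this for elliptic curves and their symmetric powers, and for initial conditions given by cycle classes. Ren [Re] treated K3 families with initial condition in the Hodge line.

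### New results

**Theorem A.** *An almost integral series (1) of height at most two is the diagonal of an element of $\mathbb Q(x,y,z)$. Every globally bounded ${}_3F_2$ with rational parameters is the diagonal of a rational function.*

This covers (2), the whole list of 116, and every balanced integral factorial ratio with two more factorials in the denominator than in the numerator.

A *period of a family of curves* is a function $\int_\gamma\omega$. Here $X$ is a smooth projective curve over a finite extension of $\overline{\mathbb Q}(t)$, $\omega\in H^1_{\rm dR}(X)$, and $\gamma\in H_1(X_t,\mathbb C)$. By the Lefschetz hyperplane theorem, this includes the periods of $H^1$ of abelian schemes.

**Theorem B.** *Let $f\in\overline{\mathbb Q}[[t]]$ be an almost integral period of a family of curves. Then $f$ is the diagonal of a rational function in three variables. If the minimal differential equation of $f$ has finite local monodromy at $0$, then $f$ is algebraic.*

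So both conjectures hold for these equations, in every genus and for every initial condition.

**Corollary C.** *Both conclusions hold for every almost integral solution of an equation of geometric origin of order at most two.*

Theorem B needs the following result, which resembles Wüstholz's analytic subgroup theorem with the Cartier operator in place of the period matrix. Let $B$ be an abelian variety over a number field, and let $\eta\in H^1_{\rm dR}(B)$. For almost all primes $\mathfrak p$, the Cartier operator sends $\eta\bmod\mathfrak p$ to an invariant form $C_{\mathfrak p}\eta$.

**Theorem D.** *Let $\partial\in\operatorname{Lie}B$. Suppose $\langle C_{\mathfrak p}\eta,\partial\rangle=0$ for all but finitely many $\mathfrak p$. Then $\eta$ restricts to zero on the smallest abelian subvariety $B_\partial$ whose Lie algebra contains $\partial$.*

The case where $C_{\mathfrak p}\eta$ itself vanishes is due to the Chudnovskys, André and Bost [CC, An, Bo].

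**Theorem E.** *Assume the generalized Hodge conjecture. Then every irreducible almost integral series (1) of height $m$ is the diagonal of a rational function in $m+1$ variables.*

By [HK], height $m$ requires at least $m+1$ variables, so the counts in Theorems A and E are optimal. Only Theorem E is conditional. We do not prove Christol's conjecture in general, and we do not exhibit the rational function for (2).

### Method

Christol [C1] related diagonals to integrals over vanishing tori; see also [An, Ch. IX]. The Euler integral for (2) is not of this kind. We show that integrality bounds the Hodge numbers of all Galois conjugates of the monodromy. The same equation then occurs in a different family, of abelian ninefolds, where (2) is an integral over vanishing circles. The re-indexing of Hodge structures that we use is due to Simpson [Si, Thm. 5].

Theorem D is proved by a transcendence argument that gives very unequal weights to the coordinates. The idea of combining unequal weights with Frobenius congruences comes from the work [OA] on Landau–Siegel zeros.

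## 2. Diagonals and vanishing cycles

Put $\theta=t\,d/dt$. Let $\mathcal A_r$ be the space of diagonals of algebraic series in $\mathbb C[[x_1,\dots,x_r]]$. Let $\mathcal P_r$ be the set of Puiseux series $t^{-a}g(t^{1/e})$ with $g\in\mathcal A_r$. Substituting $x_rx_{r+1}$ for $x_r$ shows that $\mathcal A_r\subset\mathcal A_{r+1}$. The next lemma is essentially known [DL, HK].

**Lemma 1.**

(a) *If $\sum c_{\mathbf n}x^{\mathbf n}$ is algebraic and $e_i\ge1$, then $\sum c_{e_1n,\dots,e_rn}t^n\in\mathcal A_r$. The set $\mathcal P_r$ is a $\theta$-stable vector space over the algebraic Puiseux series, and $\mathcal P_r\cap\mathbb C[[t]]=\mathcal A_r$.*

(b) *If $f\in\mathcal A_r$ has coefficients in a number field $K$, then $f$ is the diagonal of a rational function over $K$ in $r+1$ variables.*

*Proof.* (a) Algebraic series $G$ are stable under averaging over roots of unity, under $x_i\mapsto x_i^e$, under $x_i\partial/\partial x_i$, and under $G\mapsto(G-G|_{x_i=0})/x_i$. They are also stable under multiplication by algebraic series in $x_1\cdots x_r$. All the claims follow.

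(b) An algebraic series lies in a standard étale neighbourhood of the origin. So $G=W(x,y(x))$, where $P(x,y(x))=0$, $y(0)=0$, $P_y(0,0)\ne0$, and $W$ is rational and regular at the origin. The function
$$R(x,y)=y\,(WP_y/P)(yx_1,\dots,yx_r,y)$$
is regular at the origin. The residue theorem gives $[x^{\mathbf n}]G=[x^{\mathbf n}y^{n_1+\dots+n_r}]R$. Averaging over $y\mapsto\zeta y$ with $\zeta^r=1$ gives a function $R'(x,y^r)$, and $R'$ has the same diagonal as $G$.

Normalize the denominator of $R'$ to have constant term $1$. Specialize the finitely many coefficients to $\overline{\mathbb Q}$ over $K$, and take the normalized trace to $K$. ∎

A *family* is a smooth projective morphism $Y\to S$, where $S$ is a smooth complex curve with a nonconstant function $t$ and a chosen place above $t=0$. We freely shrink $S$ and replace it by finite covers. Thus we may assume that $s=t^{1/e}$ is a parameter at the chosen place and that the local monodromy is unipotent. Write $N$ for its logarithm.

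**Proposition 2.** *If $\omega$ is an algebraic section of $H^w_{\rm dR}(Y/S)$ and $\gamma\in N^wH_w(Y_s,\mathbb C)$, then $\int_\gamma\omega\in\mathcal P_{w+1}$.*

*Proof.* Multiplying by a projective space and cutting by hyperplanes, we may assume that the fibres have dimension $w$. This is allowed because the induced map on $H_w$ is surjective. Take a semistable model, with special fibre $Y_0$. At a point $P$ where $w+1$ components meet, there are algebraic local coordinates with $s=x_0\cdots x_w$. The equations $|x_1|=\dots=|x_w|=\epsilon$ define a torus $\tau_P\subset Y_s$.

Consider the nearby cycle spectral sequence $H^p(Y_0,R^q\psi\mathbb C)\Rightarrow H^{p+q}(Y_s)$. Monodromy acts trivially on each $R^q\psi\mathbb C$, and the edge map in degree $w$ is restriction to the tori $\tau_P$. The kernel of this map has a filtration with $w$ graded pieces on which monodromy is trivial. It is therefore killed by $N^w$. Dually, $N^wH_w$ lies in the span of the $\tau_P$.

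On an affine neighbourhood of $P$, the class $\omega$ is represented by
$$s^{-a}G\,\frac{dx_1}{x_1}\cdots\frac{dx_w}{x_w},$$
with $G$ regular at $P$. So $G$ is an algebraic series in $x_0,\dots,x_w$. The integral over $\tau_P$ is $(2\pi i)^ws^{-a}$ times the diagonal of $G$, evaluated at $s$. ∎

Let $L$ be a Fuchsian operator with local system of solutions $\mathbb V$. The horizontal sections of the module $\mathscr D/\mathscr DL$ form the dual system $\mathbb M$. Suppose that $\mathbb M$ embeds in $H^w$ of a family. By the Riemann–Hilbert correspondence, $\mathscr D/\mathscr DL$ embeds in $H^w_{\rm dR}$. If $\omega$ is the image of $1$, then $\gamma\mapsto\int_\gamma\omega$ maps $H_w$ onto $\mathbb V$. Hence
$$N^w\mathbb V\subset\mathcal P_{w+1}.\tag{3}$$

## 3. Lowering the weight

We say that an irreducible complex local system $\mathbb M$ has *level at most $w$* if two conditions hold. Its traces are integers of a number field. Each Galois conjugate $\mathbb M^\sigma$ underlies a polarizable complex variation of Hodge structure with Hodge degrees in $\{0,\dots,w\}$.

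**Lemma 3.** *Such an $\mathbb M$ is a summand of $\mathbb W_{\mathbb C}$ for a polarizable integral variation $\mathbb W$ of types $(p,w-p)$ with $0\le p\le w$. If $w=0$, then $\mathbb M$ has finite monodromy. If $w=1$, then $\mathbb W_{\mathbb Q}$ is a summand of $H^1$ of a family of curves.*

*Proof.* Each conjugate preserves a nondegenerate Hermitian form, so $\overline{\sigma(\operatorname{tr}g)}=\sigma(\operatorname{tr}g^{-1})$ for all $\sigma$. The trace field is therefore totally real or CM. A central simple algebra over a number field splits over a cyclotomic extension. So $\mathbb M$ has a model $\mathbb M_E$ over a CM field $E$.

Irreducibility and the integrality of the traces give an invariant lattice $\mathbb W\subset\mathbb M_E$. We have $\mathbb W_{\mathbb C}=\bigoplus_{\sigma:E\to\mathbb C}\mathbb M^\sigma$. Choose one $\sigma$ from each complex conjugate pair. Give the part of degree $p$ in $\mathbb M^\sigma$ the type $(p,w-p)$, and give $\mathbb M^{\bar\sigma}$ the conjugate decomposition. This makes $\mathbb W$ a variation of weight $w$.

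The invariant sesquilinear forms on $\mathbb M_E$ form an $E$-line, which contains a nonzero Hermitian form $\psi$. Each $\psi^\sigma$ is a real multiple of the polarization of $\mathbb M^\sigma$. By weak approximation, there is $a\in E^\times$ with $\bar a=(-1)^wa$ such that the real numbers $i^{-w}\sigma(a)$, for the chosen $\sigma$, have the signs of these multiples. A positive multiple of $\operatorname{Tr}_{E/\mathbb Q}(a\psi)$ then polarizes $\mathbb W$.

If $w=0$, the monodromy preserves a lattice and a definite form, so it is finite. If $w=1$, then $\mathbb W$ is $H^1$ of an abelian scheme [D1, 4.4.3]. Cutting by hyperplanes gives the family of curves. ∎

## 4. Hypergeometric series

### 4.1. What integrality gives

Let $f=\sum f_nt^n$ be an almost integral series (1), and let $\ell\ge3$ be a common denominator of its parameters. Write $\langle x\rangle\in(0,1]$ for the representative of $x$ modulo $\mathbb Z$. Replace each parameter by its representative and cancel common factors. This gives
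$$f_n=R(n)h_n,\qquad h_n=\prod_{i=1}^r\frac{(a_i)_n}{(b_i)_n},\qquad a_i,b_j\in(0,1],\quad a_i\ne b_j.$$
The zeros and poles of $R\in\mathbb Q(n)$ have the form $-c$ with $c\in\frac1\ell\mathbb Z\setminus\mathbb Z_{\le0}$. For $u\in(\mathbb Z/\ell)^\times$ and $0<x<1$, put
$$\xi_u(x)=\#\{i:\langle ua_i\rangle\le x\}-\#\{j:\langle ub_j\rangle\le x\}.$$
Also put
$$\mu(c)=\#\{i:a_i-c\in\mathbb Z_{>0}\}+\#\{j:c-b_j\in\mathbb Z_{\ge0}\}.$$
The following is a form of Christol's criterion [C2].

**Lemma 4.**

(a) *We have $0\le\xi_u\le m$ for every $u$.*

(b) *Suppose $R$ has a pole of order $\mu(c)+e$ at $-c$, with $e\ge1$. Then $c\notin\mathbb Z$, and for every $u$ both one-sided limits of $\xi_u$ at $\langle uc\rangle$ lie in $[e,m-e]$.*

*Proof.* Let $p$ be a large prime with $pu\equiv1\pmod\ell$. For each of the finitely many relevant $c$, the integer $k_c=p\langle uc\rangle-c$ is the unique $k\in[0,p)$ with $v_p(c+k)>0$, and this valuation is $1$. So for $0\le n<p$,
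$$v_p(h_n)=\#\{i:k_{a_i}<n\}-\#\{j:k_{b_j}<n\}.\tag{4}$$
For $x\notin\frac1\ell\mathbb Z$ and $n=\lfloor xp\rfloor$, we get $v_p(f_n)=\xi_u(x)$ once $p$ is large. Thus $\xi_u\ge0$. The identity
$$\xi_u(x)+\xi_{-u}(1-x)=m,\tag{5}$$
valid away from the jumps, gives the upper bound.

For (b), take $n=k_c$. If a parameter $a$ is congruent to $c$ modulo $\mathbb Z$, then $k_a<k_c$ exactly when $a>c$. So (4) gives $v_p(h_n)=\mu(c)$ for integral $c$. For nonintegral $c$, it gives $\mu(c)$ plus the smaller one-sided limit of $\xi_u$ at $\langle uc\rangle$. Now use $v_p(f_n)\ge0$ and (5). ∎

If $r=0$, then $R$ is a polynomial and $f$ is rational. Assume from now on that $r\ge1$. Then $m\ge1$, since otherwise $\xi_1$ would vanish identically while having a jump. So exactly $m$ of the $b_j$ equal $1$, and no $a_i$ does.

### 4.2. Hodge numbers

The series $h=\sum h_nt^n$ is killed by
$$L=\prod_j(\theta+b_j-1)-t\prod_i(\theta+a_i).$$
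Define $\mathbb V$ and $\mathbb M$ as in §2. We use two known results.

* **Levelt; Beukers–Heckman** [BH, §3]. The monodromy is irreducible and defined over $\mathbb Z[\zeta_\ell]$. Its conjugate $\mathbb M^u$ has parameters $ua_i,ub_j$. At $1$ the local monodromy is a pseudo-reflection. At $0$ it has exactly one Jordan block with eigenvalue $1$, of size $m$.
* **Fedorov** [Fe, Thm. 1]. The system $\mathbb M^u$ underlies a polarizable complex variation of Hodge structure, unique up to shift. Up to shifting or reversing the degrees, its $p$-th Hodge number is the number of unit steps of $\xi_u$ from $p$ up to $p+1$.

By Fedorov's theorem and Lemma 4(a), **$\mathbb M$ has level at most $m-1$**. Also $h$ is invariant at $0$, so it spans the eigenline of the Jordan block. Thus **$h\in N^{m-1}\mathbb V$**. Lemma 3 and (3) now give
$$h\in\mathcal A_m\qquad\text{for }m=1,2.\tag{6}$$

This already settles (2). In that example, for $u=1,2,4$, the jumps of $\xi_u$ have signs $+-++$, $++-+$ and $+-++$. The Hodge numbers are $(2,1)$ or $(1,2)$, and $\mathbb W$ has rank $18$.

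**Lemma 5.** *If $h\in\mathcal A_m$, then $\sum Q(n)h_nt^n\in\mathcal A_m$ whenever $Q$ is a polynomial or $Q=(n+c)^{-e}$ with $e\le\mu(c)$. If moreover $f$ is irreducible, then $f\in\mathcal A_m$.*

*Proof.* Consider the rational functions $Q$, without poles in $\mathbb Z_{\ge0}$, for which the sum lies in $\mathcal A_m$. By Lemma 1 they form a $\mathbb Q[n]$-module. This module contains $1$ and the reduced fractions
$$\frac{h_{n+k}}{h_n}=\prod_i\frac{(n+a_i)_k}{(n+b_i)_k},\qquad \frac{h_{n-k}}{h_n}=\prod_i\frac{(n+b_i-k)_k}{(n+a_i-k)_k}.$$
The second vanishes for $0\le n<k$, because some $b_i$ equals $1$. Bézout's identity gives the first claim.

If $f$ is irreducible, no cancellation occurred in §4.1. Each parameter then contributes only simple poles to $R$, and only at points where that parameter is counted by $\mu$. ∎

### 4.3. The remaining poles

**Lemma 6.** *Let $m=2$ and $c\in\frac1\ell\mathbb Z\setminus\mathbb Z$. Suppose that $\xi_u=1$ near $\langle uc\rangle$ for all $u$. Then $\sum h_nt^n/(n+c)\in\mathcal A_2$.*

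*Proof.* Take $\mathbb W$ from Lemma 3, with $E=\mathbb Q(\zeta_\ell)$. Let $j:S_0=\mathbb P^1\setminus\{0,1,\infty\}\to\mathbb P^1$ be the inclusion. For rational $x\in(0,1)$ that is not a jump of $\xi_u$, let $\mathbb M^u_x$ be the twist of $\mathbb M^u$ by the rank one module generated by $t^x$. The Euler characteristic formula shows that
$$H_{u,x}=H^1(\mathbb P^1,j_*\mathbb M^u_x)$$
is a line. By Zucker's theorem [Zu], it has a Hodge type $(p_u(x),2-p_u(x))$ with $p_u(x)\in\{0,1,2\}$.

*Step 1: the Hodge type.* The quotient $H^1(S_0,\mathbb M^u_x)/H_{u,x}$ is the space of coinvariants at $t=1$, whose Hodge numbers do not depend on $x$. The Hodge numbers of $H^1(S_0,\mathbb M^u_x)$ are minus the Euler characteristics of the graded pieces of the logarithmic de Rham complex [Zu, §13]. That complex is built on the Deligne extension $\overline{\mathcal M}$, with residues in $[0,1)$.

Sum these numbers with weights $p$ and apply Riemann–Roch. Up to constants independent of $x$, this gives
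$$p_u(x)=\deg\overline{\mathcal M}=-\sum_j\{x-ub_j\}-\sum_i\{ua_i-x\}=-\xi_u(x).$$
Since $\xi_u$ equals $0$ near $0$ and $2$ near $1$, we must have $p_u=2-\xi_u$. Hence $H=\bigoplus_uH_{u,\langle uc\rangle}$ has type $(1,1)$. It is a subspace of $H^1(\mathbb P^1,j_*\mathbb W_{\mathbb C})$ on the cover with coordinate $t^{1/\ell}$. It is defined over $\mathbb Q$, because the Galois group permutes its summands.

*Step 2: exactness.* Let $X\to S$ be the family of curves from Lemma 3, with $t^{1/\ell}\in\mathbb C(S)$, and let $\overline X$ be a smooth semistable compactification. By §2, $h=\int_\gamma\omega$, where $\gamma$ is a combination of vanishing circles.

The module $\mathscr D/\mathscr DL$ is irreducible on $\mathbb G_m$ [K1, Cor. 3.2.1], so it is the minimal extension across $t=1$. The class of
$$\Omega=t^c\,\frac{dt}t\wedge\omega$$
therefore comes from $H$. The Leray spectral sequence of $\overline X$ respects Hodge structures [Zu, §15], so $H$ lifts to a rational subspace of type $(1,1)$ in $H^2(\overline X)$. By the Lefschetz $(1,1)$ theorem, that subspace vanishes on a dense affine open set. Hence $\Omega=d\beta$ for a rational one-form $\beta$.

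*Step 3: integration.* At a node $s=x_0x_1$, substitute $x_0=x_0'x_1^k$. For large $k$, any given nonzero germ becomes a monomial times a unit. So for $|s|\ll\epsilon$ the vanishing circle $|x_1|=\epsilon$ avoids all poles. On the fibres, $\beta=s^{-a}G(x_0',x_1)\,dx_1/x_1$ for an algebraic series $G$. The integral of $\beta$ over the circle is
$$2\pi i\,s^{-a}\sum_n G_{n,(k+1)n}s^n,$$
which lies in $\mathcal P_2$ by Lemma 1. By Stokes' theorem, $\theta\int_\gamma\beta=t^ch$. Therefore $\sum h_nt^{n+c}/(n+c)\in\mathcal P_2$, and Lemma 1 finishes the proof. ∎

*Proof of Theorem A.* Let $m\le2$ and expand $R$ in partial fractions. By Lemma 4(b), a term not covered by (6) and Lemma 5 can occur only if $m=2$ and $\xi_u=1$ on both sides of $\langle uc\rangle$ for all $u$. In that case $\mu(c)=0$ and the pole is simple, so Lemma 6 applies. Thus $f\in\mathcal A_2$, and we conclude by Lemma 1(b).

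A nonterminating ${}_3F_2$ has height at most three. In height three it is irreducible, and $h$ is the diagonal of $\prod_{i=1}^3(1-x_i)^{-a_i}$. Apply Lemmas 5 and 1(b). ∎

### 4.4. Proof of Theorem E

The generalized Hodge conjecture concerns a smooth projective complex variety $Z$ and a rational Hodge substructure of $H^{w+2c}(Z)$ whose types satisfy $p,q\ge c$. It asserts that this substructure lies in the Gysin image of $H^w(Y)$ for some smooth projective $Y\to Z$ with $\dim Y=\dim Z-c$.

Take $\mathbb W$ from Lemma 3, with $w=m-1$ and $E=\mathbb Q(\zeta_\ell)$. By [K2, Thm. 8.4.1], the rigid system $\mathbb M$ is a $\mu_\ell$-eigenspace in the top weight quotient of the compactly supported cohomology of a smooth affine family. That quotient embeds in the cohomology of a smooth compactification. So $\mathbb M_E$ underlies a variation $\mathbb W'$, with $E$-action, which is a summand of the cohomology of a family.

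By uniqueness, the two Hodge decompositions of $\mathbb M^u$ differ by a shift $n(u)$, and $n(u)+n(-u)$ is constant. Any such function is a constant plus a sum of indicator functions of CM types. Hence $\mathbb W_{\mathbb Q}$ is a Tate twist of
$$\mathbb W'\otimes_EH^1(A_1)\otimes_E\dots\otimes_EH^1(A_k)$$
for some CM abelian varieties $A_i$. Thus $\mathbb W_{\mathbb Q}(-c)$ is a summand of $H^{w+2c}$ of a family $Z\to S$. Multiplying by a projective space, we may take $c\ge0$.

Apply the conjecture at a very general point of $S$. Spread out the resulting map $Y\to Z_s$ over a connected smooth variety dominating $S$. The Gysin map is a map of local systems, so its image contains $\mathbb W_{\mathbb Q}$ everywhere. Restrict to a curve dominating $S$. By semisimplicity [D1, 4.2.6], $\mathbb M$ embeds in $H^{m-1}$ of a family. Now (3) gives $h\in\mathcal A_m$, and Lemmas 5 and 1(b) finish the proof. ∎

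## 5. The Cartier operator: proof of Theorem D

### 5.1. Set-up

Suppose that $\eta$ is nonzero on $B_\partial$. Replace $B$ by $B_\partial$, and then by its quotient by the largest abelian subvariety on which $\eta$ vanishes. The hypothesis is preserved, because the Cartier operator commutes with pullback. We may thus assume that $g=\dim B\ge1$ and that:

1. $\exp(\mathbb C\partial)$ is Zariski dense in $B$;
2. $\eta$ is nonzero on every nonzero abelian subvariety.

Choose a basis $\partial_1=\partial,\partial_2,\dots,\partial_g$ of $\operatorname{Lie}B$, with dual coordinates $z_i$. Choose an effective very ample divisor $\Theta$ not containing $0$. On $B^\circ=B\setminus\Theta$, represent $\eta$ by a closed one-form, and choose regular functions $X_1,\dots,X_g$ that are local coordinates at $0$. Let $K$ be a number field over which all this is defined.

The function $Y(z)=\int_0^z\eta$ is meromorphic on $\mathbb C^g$ and changes by constants under periods. Replacing $\Theta$ by a multiple, we may assume that it bounds the poles of $Y$ and the $X_i$. Let $\vartheta$ be a theta function with divisor $\Theta$ and $\vartheta(0)=1$. Then
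$$\vartheta,\ \vartheta X_i,\ \vartheta Y\ \text{ are entire and }\ O(e^{c|z|^2}).\tag{7}$$
The same construction applies at every complex embedding of $K$.

Let $G=B^\circ\times\mathbb A^1$, with last coordinate $y$ and origin $o$. Lift the $\partial_i$ to $G$ by setting $\partial_iy=\langle\eta,\partial_i\rangle$. These vector fields commute and span the kernel of $dy-\eta$. Their leaf through $o$ is $y=Y(z)$.

For an integer $\lambda\ge1$, define the degree and the *weight* of a multi-index by
$$|\mathbf n|=n_1+\dots+n_g,\qquad\|\mathbf n\|=n_1+\lambda(n_2+\dots+n_g).$$

### 5.2. A weighted zero estimate

The method is that of the classical zero estimates on group varieties [Ph]. Put $c_0=(g+1)5^g\Theta^g$.

**Lemma 7.** *Let $1\le k\le D\le T$ be integers. Suppose $\lambda>c_0$ and $\lambda T^g>c_0kD^g$. Let $P\ne0$ have degree at most $D$ in $X$ and at most $k$ in $y$. Then $P(X(z),Y(z))$ contains a monomial $z^{\mathbf n}$ with $\|\mathbf n\|\le g(g+1)\lambda T$.*

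*Proof.* Suppose not, and put $F=P(X,y)$. For $0\le j\le g+1$, let $I_j\subset\mathcal O(G)$ be generated by the $\partial^{\mathbf n}F$ with $n_1\le j\lambda T$ and $n_i\le jT$ for $i\ge2$. All these ideals vanish at $o$. The dimensions at $o$ of their zero sets are nonincreasing and lie in $[0,g]$. So for some $j$, the zero sets of $I_j$ and $I_{j+1}$ share an irreducible component $V\ni o$. Let $r$ be its codimension, and let $e$ be the length of $\mathcal O/I_j$ at its generic point.

*Upper bound for $e$.* For small $u\in\mathbb C^g$, consider
$$\left(\frac{\vartheta(z+u)\vartheta(z-u)}{\vartheta(z)^2}\right)^{D+k}P\bigl(X(z+u),\,y+Y(z+u)-Y(z)\bigr).$$
This is periodic in $z$, with poles bounded by $(2D+3k)\Theta$. It is therefore a section of the very ample bundle $\mathcal O(5D\Theta)\boxtimes\mathcal O(k)$ on $B\times\mathbb P^1$. Its coefficient of $u^{\mathbf n}$ is $\partial^{\mathbf n}F/\mathbf n!$ plus an $\mathcal O(G)$-combination of the $\partial^{\mathbf n'}F$ with $\mathbf n'<\mathbf n$. So $I_j$ is generated by sections of this bundle.

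Cut by $r$ general such sections in $I_j$. The refined Bézout inequality [Fu, §12.3] gives
$$e\deg\overline V\le\deg(B\times\mathbb P^1)=c_0kD^g.$$
If $\dim V\ge1$, then $\deg\overline V\ge kD^{\dim V-1}$. Hence
$$e\le c_0kD^g\quad\text{always},\qquad e\le c_0D^r\quad\text{if }\dim V\ge1.\tag{8}$$

*Lower bound for $e$.* Suppose that the $\partial_i$ with $i\in J\ne\emptyset$ are independent in the normal space at a general point of $V$. Their integral manifold meets $V$ in a reduced point. Near that point, $\mathcal O/I_j$ is an iterated extension of $e$ copies of $\mathcal O_V$. So the restriction of $I_j$ to the integral manifold has colength at most $e$.

On the other hand, $\partial^{\mathbf n}I_j\subset I_{j+1}$ vanishes on $V$ whenever $n_1\le\lambda T$ and the other $n_i$ are at most $T$. Therefore
$$e>T^{|J|},\qquad\text{and}\qquad e>\lambda T^{|J|}\ \text{ if }1\in J.\tag{9}$$

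*Conclusion.* If $V$ is a point, take $J=\{1,\dots,g\}$. Then (8) and (9) contradict the hypothesis.

Let $\dim V\ge1$. We claim that $dy-\eta$ does not vanish identically on $V$. Otherwise the class $\eta$ vanishes on a smooth projective model of $V$, and so on the image of its Albanese variety in $B$. By condition 2, $V$ maps to a point of $B$. Then $dy=0$ on $V$, so $V$ is a point. This proves the claim, and it follows that the $\partial_i$ span the general normal space of $V$.

If $\partial_1$ is not tangent to $V$, choose $J\ni1$ with $|J|=r$. Then $\lambda T^r<c_0D^r$, which is false. If $\partial_1$ is tangent to $V$, then $V$ dominates $B$ by condition 1. In that case $r=1$ and $e\le\operatorname{ord}_VF\le k\le T$, contradicting (9). ∎

### 5.3. Denominators

Fix $\lambda$. Choose algebraic local coordinates over $K$ with
$$x_i=z_i+O(|z|^{\lambda+1}).$$
This change of variables preserves both the order of a series and its part of least weight. Write $Y=\sum y_{\mathbf n}x^{\mathbf n}$.

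The $X_i$ and the partial derivatives of $Y$ are algebraic in $x$. By Eisenstein's theorem, there is an integer $M$ such that all $M^{|\mathbf n|}[x^{\mathbf n}]X_i$ and all $M^{|\mathbf n|}n_iy_{\mathbf n}$ are integral. Take $M$ divisible by all primes $p\le\lambda$, all ramified or bad primes, and all primes where the hypothesis fails. For $p\nmid M$, the power of $p$ needed to clear the denominator of $y_{\mathbf n}$ divides $\gcd(n_1,\dots,n_g)$.

The hypothesis of the theorem enters only through the following fact:
$$y_{\mathbf n}\text{ is }p\text{-integral whenever }p\nmid M\text{ and }\|\mathbf n\|<\lambda p.\tag{10}$$
To prove it, we need only treat $\mathbf n=(pa,0,\dots,0)$ with $1\le a<\lambda$. Restrict to the curve $x_2=\dots=x_g=0$. On this curve, for $\mathfrak p\mid p$,
$$C_{\mathfrak p}\eta=\sum_{a\ge1}(pa\,y_{pa,0,\dots,0})^{1/p}\,x_1^{a-1}dx_1.$$
By hypothesis this is a combination of $dz_2,\dots,dz_g$, which vanish to order at least $\lambda$ on the curve. So $pa\,y_{pa,0,\dots,0}\equiv0\pmod{\mathfrak p}$ for $a<\lambda$. This proves (10).

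Now put $n=|\mathbf n|$ and $v=\|\mathbf n\|/\lambda\le n$. Consider the coefficient of $x^{\mathbf n}$ in $X^{\mathbf a}Y^j$ with $j\le k$. Let $p>\sqrt n$ and $p\nmid M$. In each term of this coefficient, each factor from $Y$ contributes at most one $p$ to the denominator. By (10), at most $\min(k,v/p)$ factors do so. A denominator for the coefficient is therefore
$$q(n,v)=M^{2n}\prod_{p\le\sqrt n}p^{k\lfloor\log_pn\rfloor}\ \prod_{i=1}^k\ \prod_{p\le v/i}p.$$
Chebyshev's bound $\sum_{p\le x}\log p\le2x$ gives
$$\log q(n,v)\le2n\log M+k\sqrt n\log n+2v(1+\log k).\tag{11}$$

### 5.4. The auxiliary function

Choose the parameters in the following order.

* A rational $\delta>0$ with $[K:\mathbb Q]\,g!\,\delta^g\le1/(32g)$.
* $\epsilon=\delta/(16g^2(g+1))$, and an integer $\lambda>c_0\epsilon^{-g}$.
* A large integer $\kappa$ such that $\delta\kappa$ and $\epsilon\kappa$ are integers. Put $k=\kappa^g$.
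* An integer $D$, large in terms of $\kappa$. Put $T_0=\delta\kappa D$ and $T=\epsilon\kappa D$.

Below, $c$ denotes constants independent of $\kappa$ and $D$.

We seek a nonzero $P\in\mathbb Z[X,y]$, of degrees at most $D$ and $k$, such that $F=P(X(z),Y(z))$ vanishes to order $T_0$. There are at least $kD^g/g!$ unknowns and at most $[K:\mathbb Q]T_0^g$ equations over $\mathbb Q$. The exponent in Siegel's lemma is therefore at most $1/(16g)$.

In the coordinates $x$, the coefficients of these equations have conjugates bounded by $e^{cT_0}$ and common denominator $q(T_0,T_0)$. By (11), Siegel's lemma gives such a $P$, with largest coefficient $|P|$ satisfying
$$\log|P|\le\tfrac18T_0\log\kappa+cT_0.\tag{12}$$

By Lemma 7, $F\ne0$. Let $bz^{\mathbf n}$ be a nonzero term of least weight. Then $n=|\mathbf n|\ge T_0$, and Lemma 7 gives
$$v=\|\mathbf n\|/\lambda\le g(g+1)T\le n/(16g).$$
The number $b$ is also the coefficient of $x^{\mathbf n}$. So $qb$ is a nonzero algebraic integer, where $q=q(n,v)$ satisfies
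$$\log q\le\tfrac18n\log\kappa+cn.$$

Finally, $b$ is the coefficient of $z^{\mathbf n}$ in the entire function $\vartheta^{D+k}F$. Apply Cauchy's inequality on the polydisc of radius $\sqrt\kappa$. By (7) and (12), for every embedding $\sigma$ of $K$,
$$\log|\sigma b|\le-\tfrac12n\log\kappa+\log|P|+c\kappa D\le-\tfrac38n\log\kappa+cn.$$
Thus $\log|\sigma(qb)|\le n(c-\frac14\log\kappa)$ for all $\sigma$. For large $\kappa$, the norm of $qb$ is a nonzero integer of absolute value less than $1$. This contradiction proves Theorem D. ∎

## 6. Periods of curves

### Proof of Theorem B

Write $f=\int_\gamma\omega$. Enlarge the function field $\mathbb K$ so that $X$ has a regular semistable model $\mathcal X$ at $s=0$, with smooth components. Let $\mathcal B$ be the ring of almost integral Laurent series in $s$. It contains $\mathbb K$ by Eisenstein's theorem.

**Step 1: an integral horizontal section.** The differential module $H^1_{\rm dR}(X)$ is semisimple [D1, 4.2.6]. So the module $\mathscr Df\subset\mathcal B$ is isomorphic to a direct summand of it. We may take $\omega$ to correspond to $f$. All periods of $\omega$ then satisfy the minimal equation of $f$. Projection onto this summand and Poincaré duality give a horizontal section
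$$v\in H^1_{\rm dR}(X)\otimes\mathcal B\qquad\text{with}\qquad\langle v,\omega\rangle=f.$$

Let $\mathcal H$ be the relative logarithmic de Rham cohomology of $\mathcal X$. Its connection has nilpotent residue [St]. So $v$ is regular and convergent at $0$, and it corresponds to an element of $\ker N\subset H^1(X_s,\mathbb C)$.

Let $B$ be the product of the Jacobians of the components of the special fibre $X_0$. We have $\ker N=H^1(X_0)$, and restriction to the components gives an exact sequence
$$0\to\operatorname{im}N\to\ker N\xrightarrow{\ \rho\ }H^1(B)\to0.$$
This sequence is defined over $\mathbb Q$ in Betti cohomology and over $\overline{\mathbb Q}$ in de Rham cohomology. Put $\eta=\rho(v)\in H^1_{\rm dR}(B/\overline{\mathbb Q})$.

**Step 2: reduction modulo primes.** Let $\mathcal U$ be the largest submodule of $F^1\mathcal H$ stable under the connection, and let $\mathbb U$ be its local system. The polarization is definite on $F^1$, so $\mathbb U$ is unitary and is killed by $N$. Put $U=\rho(\mathbb U)$. This is a subspace of $H^0(B,\Omega^1)$ defined over $\overline{\mathbb Q}$. We claim that
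$$C_{\mathfrak p}\eta\in U\bmod\mathfrak p\qquad\text{for almost all }\mathfrak p.\tag{13}$$

Choose $A=\mathcal O_K[1/M]$ so that $\mathcal X$, $\mathcal H$, $\mathcal U$ and $v$ extend over $A[[s]]$, compatibly with reduction. This is where the integrality of $v$ is used.

The Gauss–Manin connection is the obstruction to lifting a relative de Rham class to an absolute one. So on an affine cover of $\mathcal X$, the section $v$ is represented by closed absolute logarithmic one-forms $\Xi_\alpha$ whose differences are exact. Modulo $\mathfrak p$, their images under the Cartier operator glue to a global logarithmic form $\Psi$.

At a smooth point of the special fibre, expand
$$\Xi_\alpha=\sum x^is^j\left(a_{ij}\frac{dx}x+b_{ij}\frac{ds}s\right),\qquad \Psi=\sum x^is^j\left(a_{pi,pj}^{1/p}\frac{dx}x+b_{pi,pj}^{1/p}\frac{ds}s\right).$$
Closedness of $\Xi_\alpha$ says that $ja_{ij}=ib_{ij}$ in characteristic zero. Dividing by $p$ gives $ja_{pi,pj}=ib_{pi,pj}$. Hence $\Psi$ is closed too. It therefore defines a horizontal section $\psi$ of $F^1\mathcal H\bmod\mathfrak p$. The terms with $j=0$ show that $\psi(0)$ restricts to $C_{\mathfrak p}\eta$ on the components of $X_0$.

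The module $\mathcal U$ is cut out by the linear forms vanishing on $F^1$ together with finitely many of their derivatives. This remains true modulo almost all $\mathfrak p$. A horizontal section of $F^1$ is killed by all these forms. So $\psi\in\mathcal U\bmod\mathfrak p$, which proves (13).

**Step 3: applying Theorem D.** Apply Theorem D to each member of a basis of $U^\perp\subset\operatorname{Lie}B$. It shows that $\eta$ vanishes on an abelian subvariety $B'$ with $U^\perp\subset\operatorname{Lie}B'$. Put $H'=H^1(B/B',\mathbb Q)$. Then $H'^{1,0}\subset U$, and so
$$\eta\in H'_{\mathbb C}\subset\rho(\mathbb U+\overline{\mathbb U}).$$

Decompose $H^1(X_s,\mathbb C)=\bigoplus\mathbb H_i$ into isotypic components for the global monodromy. This induces a direct sum decomposition of $\ker N/\operatorname{im}N$, whose summands are permuted by $\operatorname{Aut}(\mathbb C)$. The space $H'_{\mathbb C}$ has zero projection to each summand with $\mathbb H_i$ nonunitary. Since $H'$ is rational, the same holds whenever some Galois conjugate of $\mathbb H_i$ is nonunitary.

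The sum of the remaining $\mathbb H_i$ is rational and unitary, and it has an invariant lattice. So it has finite monodromy. We conclude that
$$v=Nv_1+v_2,$$
where $v_2\in\ker N$ has finite monodromy orbit.

**Step 4: conclusion.** The function $\langle v_2,\omega\rangle$ has finitely many branches and moderate growth, so it is algebraic. The function $\langle Nv_1,\omega\rangle$ lies in $\mathcal P_2$ by Proposition 2. Thus $f\in\mathcal A_2$, and Lemma 1(b) gives the first assertion.

If the minimal equation of $f$ has finite local monodromy, then $N$ kills every period of $\omega$. In that case $\langle Nv_1,\omega\rangle=0$, and $f$ is algebraic. ∎

### Proof of Corollary C

First-order equations of geometric origin have algebraic solutions. If $L$ is reducible of order two, then $f=a\int b\,dt$ with $a$ and $b$ algebraic. The series $f/a$ is almost integral in a local parameter, so the Cartier operator kills $b\,dt$ modulo almost all primes. The residues of $b\,dt$ therefore vanish. Theorem D, applied to the Jacobian and to every $\partial$, shows that $b\,dt$ is exact. So $f$ is algebraic.

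Now let $L$ be irreducible of order two. Every conjugate of its local system is a summand of a polarized integral variation. It therefore underlies a polarizable complex variation [D2, Prop. 1.13]. Its Hodge degrees are equal or consecutive, since otherwise Griffiths transversality would give a flat line. So the level is at most one.

By Lemma 3, the local system embeds in $H^1$ of a family of curves. Spreading out and specializing gives such a family over $\overline{\mathbb Q}$ with the same local system. Horizontal maps commute with extension of constants, so $\mathscr D/\mathscr DL$ embeds in its de Rham cohomology over $\overline{\mathbb Q}$. Thus $f$ is a period of a family of curves, and Theorem B applies. ∎
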